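\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{proposition}[thm]{Proposition}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\E{\mathbb E}
\def\cA{\mathcal A}
\def\cM{\mathcal M}
\def\cR{\mathcal R}
\def\inn#1#2{\langle #1,#2\rangle}
\def\eps{\varepsilon}
\def\la{\lambda}
\def\lc{\lesssim}
\def\rank{\operatorname{rank}}
\def\supp{\operatorname{supp}}
\def\II{\mathrm{II}}

\begin{document}

\title[Averages over submanifolds of higher codimension]
{Sharp $L^p$ regularity and sharp maximal estimates for averages over submanifolds of higher codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Stein's spherical maximal theorem, with the sharp exponent, to higher codimension. Let $S$ be a generic compact $k$-dimensional submanifold of $\R^n$, where $2k\ge n+\sqrt{2n}+3$. Then the maximal average over the dilates of $S$ is bounded on $L^p$ if and only if $p>(k+1)/k$, and it is of restricted weak type at the endpoint. We also prove the optimal $L^p\to L^p_{k/p}$ estimate for a single average and, under a stronger restriction on the codimension, the optimal local smoothing estimate, for $p$ above explicit thresholds. The hypothesis is a curvature condition of third order which allows degenerate second fundamental forms and imposes no normal form on the caustics.
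\end{abstract}

\maketitle

\section{Introduction and Statement of Results}\label{intro}

Let $S$ be a smooth submanifold of $\R^n$ of dimension $k\geq 1$ and codimension $\ell=n-k\ge1$. Let $\mu=\chi\,d\sigma$, where $d\sigma$ is surface measure and $\chi\in C_c^\infty(S)$. Define
\[
\cA_tf(x)=\int f(x-ty)\,d\mu(y),\qquad \cM f(x)=\sup_{t>0}|\cA_tf(x)|,
\]
and write $\cA=\cA_1$. Standard examples, recalled in \S\ref{regularity} and \S\ref{maximalfunctions}, show that $\cA$ gains at most $k/p$ derivatives in $L^p$ and that, unless $S$ is conical, $\cM$ is unbounded for $p\le(k+1)/k$. We ask when these limits are attained.

Much is known at the two ends of the range of dimensions. For spheres the maximal theorem is due to Stein \cite{St} and, in the plane, to Bourgain \cite{B86}. Bourgain \cite{B85} also proved the restricted weak type endpoint for $n\ge3$. See \cite{Gr}, \cite{SoSt} for other hypersurfaces. For curves in $\R^3$, Pramanik and Seeger \cite{PS1} obtained the $L^p\to L^p_{1/p}$ estimate and the first maximal bounds, for large $p$. Ko, Lee and Oh \cite{KLO2} proved the Sobolev estimate in all dimensions. The sharp maximal range for nondegenerate curves is $p>n$. This was shown in \cite{KLO1}, \cite{BGHS} for $n=3$, in \cite{GMO} for $n=4$, and by Gan, Oh and Shin \cite{GOS} in general.

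For intermediate dimensions the general tool is Fourier decay. If $\widehat\mu(\xi)=O(|\xi|^{-\beta})$ with $\beta>1/2$, then $\cM$ is bounded for $p>1+1/(2\beta)$, by a theorem of Rubio de Francia \cite{RdF}. This reaches $(k+1)/k$ only when $\beta=k/2$, which requires the second fundamental form $\II_\xi$ to be nondegenerate for every normal vector $\xi\ne0$ (see the remark in \S\ref{generic}). By a theorem of Adams, Lax and Phillips \cite{ALP} that forces $\ell\le 2\log_2k+1$, and $\ell=1$ if $k$ is odd. For all other pairs $(k,\ell)$ there are degenerate normal directions at every point of every submanifold. We are not aware of an earlier theorem for generic submanifolds that gives the exponent $(k+1)/k$ in such a case. (On certain nilpotent groups this exponent was obtained in higher codimension by M\"uller and Seeger \cite{MS}, using the group law.)

We shall see that the degenerate directions cost nothing, provided that the set they sweep out is sufficiently curved. The conormal bundle
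\[
N^*S=\{(y,\xi):y\in S,\ \xi\perp T_yS,\ \xi\ne0\}
\]
is an $n$-dimensional manifold. For $v\in\R^n$ consider on it the function $h_v(y,\xi)=\inn{\xi}{v}$. We say that $S$ is of \emph{type $(\rho,r)$} if
\begin{enumerate}
\item[(i)] $\dim\ker\II_\xi\le r$ for all $(y,\xi)\in N^*S$, and
\item[(ii)] for each $v\ne0$, the Hessian of $h_v$ has rank at least $\rho$ at every critical point.
\end{enumerate}
The point $(y,\xi)$ is critical for $h_v$ exactly when $v\in\ker\II_\xi$. Thus (ii) is a curvature condition on the caustic, the set of critical values of the map $(y,\xi)\mapsto\xi$. It involves three derivatives of $S$, and it is related to the cone condition which Greenleaf and Seeger \cite{GS} introduced for fold singularities.

We say that a statement holds for \emph{generic} $S$ if, for each compact $k$-dimensional manifold $X$ without boundary, it holds for the images of an open and dense set of $C^\infty$ embeddings $X\to\R^n$. Throughout, $d$ denotes the largest integer with
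\begin{equation}\label{defd}
d(d+1)/2\le n-1 .
\end{equation}
In particular $d<\sqrt{2n}-1/2$. We show in \S\ref{generic} that a generic $S$ is of type $(n-1-d,d)$ if $2k\ge n+d$.

We begin with the regularity of a single average.

\begin{thm}\label{sobolev}
Let $S$ be of type $(\rho,r)$ with $\rho>2\ell$, and set
\[
p_\circ=2+\frac{4r}{\rho-2\ell}.
\]
Then $\cA:L^p\to L^p_{k/p}$ is bounded for $p_\circ<p<\infty$. In particular, if $2k\ge n+d+2$, this holds for generic $S$ with $p_\circ=2+4d/(2k-n-d-1)$.
\end{thm}

The order $k/p$ is best possible. If $k/n$ stays above a fixed number greater than $1/2$, the generic threshold is $2+O(n^{-1/2})$. Some restriction of this kind is needed: if the nullity $r$ is attained at a point where $\chi\neq0$, the estimate fails for $p<2+2r/(3k-r)$.

\medskip

\noindent{\it Remark.} Translation invariance plays no role in the proof. Theorem \ref{variable} below gives the optimal regularity for variable families of submanifolds with any number of parameters. For variable curves in $\R^3$ with fold singularities, a result of this kind was obtained by decoupling in \cite{PS2}.

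\medskip

The main result of the paper concerns $\cM$.

\begin{thm}\label{maximal}
Let $2k\ge n+\sqrt{2n}+3$, let $S$ be generic and let $\mu$ be surface measure on $S$. Then $\cM$ is bounded on $L^p(\R^n)$ if and only if $p>(k+1)/k$. At $p=(k+1)/k$ it is of restricted weak type.

More generally, these upper bounds hold for every $\chi$ whenever $S$ is of type $(\rho,r)$ with $\rho>2\ell$ and $p_\circ<k+1$.
\end{thm}

The third derivatives of $S$ are essential. The theorem fails for every graph of a quadratic map for which some $\II_\xi$ is degenerate and nonzero; see the end of \S\ref{maximalfunctions}.

Integration in $t$ gains a further $1/p$ derivatives, again with no loss at the endpoint.

\begin{thm}\label{localsmoothing}
Let $3k>2n+d$, let $S$ be generic, and let $\chi_1\in C_c^\infty((0,\infty))$. Then $f\mapsto\chi_1(t)\cA_tf(x)$ is bounded from $L^p(\R^n)$ to $L^p_{(k+1)/p}(\R^{n+1})$ for
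\[
2+\frac{4(d+1)}{3k-2n-d}<p<\infty .
\]
\end{thm}

These estimates have a geometric consequence, in which the threshold $\ell$ cannot be lowered.

\begin{corollary}\label{unions}
Let $S$ be generic, and let $E\subset\R^n\times(0,\infty)$ be a compact set of Hausdorff dimension greater than $\ell$. Suppose that $3k>2n+d$, or that $2k\ge n+d+2$ and $E\subset\R^n\times\{1\}$. Then $\bigcup_{(x,t)\in E}(x-tS)$ has positive Lebesgue measure.
\end{corollary}

In \cite{PS1} the multiplier is decomposed according to the distance from the caustic, and the pieces are estimated by Wolff's decoupling inequality. In our setting the caustic has singularities of high corank, and we do not decompose along it. We use instead the density decomposition of Heo, Nazarov and Seeger \cite{HNS}, which was devised for convolutions with spheres and extended to Fourier integral operators of wave type by Lee and Seeger \cite{LS}. The point is a comparison of two exponents. At frequency $\la$, the $\la^{-1}$-neighborhoods of all submanifolds with parameters in a ball of radius $R/\la$ fill only $O(R^\ell)$ times the volume of one of them. On the other hand, the curvature of the caustic makes two submanifolds with parameters $R/\la$ apart almost orthogonal, with correlation $O(R^{-\rho/2})$. This suffices when $\rho>2\ell$. Since the Hessians in (ii) have rank at most $n-1$, the method does not reach the range $k\le n/2$, which we leave open.

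\medskip

{\it Structure of the paper.} Section \ref{prelim} contains an abstract form of the density argument. It is applied to variable families in \S\ref{regularity}. In \S\ref{generic} we verify the curvature conditions for generic $S$ and deduce Theorems \ref{sobolev} and \ref{localsmoothing} and Corollary \ref{unions}. Theorem \ref{maximal} is proved in \S\ref{maximalfunctions}.

\section{A Variant of the Heo--Nazarov--Seeger Inequality}\label{prelim}

The following proposition adapts the argument of \cite{HNS}, where $\ell=1$.

\begin{proposition}\label{density}
Let $\ell,\gamma>0$ and $r\ge0$. Let $(Y,\mathfrak m)$ be a measure space and let $F_\nu\in L^1(Y)\cap L^2(Y)$ for $\nu\in\Z^N$. Suppose that
\begin{equation}\label{correlation}
|\inn{F_\nu}{F_{\nu'}}|\le C_0(1+|\nu-\nu'|)^{-\ell-\gamma}.
\end{equation}
Suppose also that for every ball $B\subset\R^N$ of radius $R\ge1$,
\begin{equation}\label{localL2}
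\Big\|\sum_{\nu\in B}c_\nu F_\nu\Big\|_2^2\le C_0R^r\sum_{\nu\in B}|c_\nu|^2,
\end{equation}
and that there is a set $\Omega_B\subset Y$ with
\begin{equation}\label{support}
\mathfrak m(\Omega_B)\le C_0R^\ell,\qquad
\int_{Y\setminus\Omega_B}|F_\nu|\,d\mathfrak m\le C_0R^{-N}\quad(\nu\in B).
\end{equation}
Then for $2+2r/\gamma<p<\infty$,
\[
\Big(\sum_\nu|\inn f{F_\nu}|^p\Big)^{1/p}\le C\|f\|_{L^p(Y)},
\]
where $C$ depends only on $C_0,N,\ell,\gamma,r$ and $p$.
\end{proposition}

\begin{proof}
Let $\theta=r/(r+\gamma)$. For $q=p'$ the condition on $p$ reads $(1+\theta)/2<1/q<1$. This range is open. By duality and real interpolation it is therefore enough to show that
\begin{equation}\label{restricted}
\Big\|\sum_{\nu\in E}c_\nu F_\nu\Big\|_q\lc(\#E)^{1/q}
\end{equation}
for all such $q$, all finite $E\subset\Z^N$, and all coefficients with $|c_\nu|\le1$.

For $\nu\in E$ let $D(\nu)$ be the supremum of $R^{-\ell}\#(E\cap B)$ over all balls $B\ni\nu$ of radius $R\ge1$. Then $1\le D(\nu)<\infty$. For $u=1,2,4,\dots$ put
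\[
E_u=\{\nu\in E:u\le D(\nu)<2u\},\qquad G_u=\sum_{\nu\in E_u}c_\nu F_\nu .
\]
A ball of radius $R\ge1$ contains at most $2uR^\ell$ points of $E_u$.

\medskip

\noindent{\it Step 1. An $L^2$ bound.} Tile $\R^N$ by cubes of side length $R=u^{1/(r+\gamma)}$. Split them into $2^N$ families, so that distinct cubes of one family are at distance at least $R$. For each family expand the square of the $L^2$ norm. Use \eqref{localL2} within each cube and \eqref{correlation} for pairs of points in different cubes. This gives
\begin{equation}\label{GuL2}
\|G_u\|_2^2\lc\Big(R^r+\sum_{i\ge0}u(2^iR)^{\ell}(2^iR)^{-\ell-\gamma}\Big)\#E\lc u^\theta\,\#E .
\end{equation}

\medskip

\noindent{\it Step 2. An $L^1$ bound.} Each point of $E_u$ lies in a ball $B$, of some radius $R\ge1$, with $\#(E\cap B)\ge uR^\ell/2$. By the Vitali lemma we can select disjoint balls $B_i$ of this kind whose triples cover $E_u$. Their radii satisfy
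\[
\sum_iR_i^\ell\le 2u^{-1}\#E,\qquad R_i^N\gtrsim\#(E\cap B_i)\gtrsim u .
\]
Let $\Omega=\bigcup_i\Omega_{3B_i}$. By \eqref{support} we have $\mathfrak m(\Omega)\lc u^{-1}\#E$, and $\int_{Y\setminus\Omega}|F_\nu|\lc u^{-1}$ for all $\nu\in E_u$. Hence
\begin{equation}\label{GuL1}
\|G_u\|_1\le\mathfrak m(\Omega)^{1/2}\|G_u\|_2+Cu^{-1}\#E\lc u^{(\theta-1)/2}\,\#E .
\end{equation}

H\"older's inequality, \eqref{GuL2} and \eqref{GuL1} now yield
\[
\|G_u\|_q\le\|G_u\|_1^{2/q-1}\|G_u\|_2^{2-2/q}\lc u^{\frac{1+\theta}2-\frac1q}(\#E)^{1/q}.
\]
The exponent of $u$ is negative, so \eqref{restricted} follows by summation.
\end{proof}

To add up dyadic frequency pieces without loss we shall use the sharp function, following \cite{PS1} and Pramanik, Rogers and Seeger \cite{PRS}. Let $\E_L$ be the operator that replaces a function by its averages over the dyadic cubes of side length $2^{-L}$. Let $G^\#=\sup_{L\in\Z}\E_L|G-\E_LG|$. The Fefferman--Stein inequality states that $\|G\|_p\lc\|G^\#\|_p$ for $G\in L^p$, $1<p<\infty$. It will be combined with the next lemma.

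\begin{lemma}\label{averaging}
Let $\kappa=N-\ell>0$, $1<q<p<\infty$ and $j\ge0$. Let $Tf(z)=\int K(z,y)f(y)\,dy$ map $L^q(\R^n)$ to $L^q(\R^N)$ with norm $O(2^{-j\kappa/q})$. Suppose that for every dyadic cube $Q\subset\R^N$ of side length $2^{-L}$, $0\le L\le j$, there is a set $\Omega_Q\subset\R^n$ with
\[
|\Omega_Q|\lc2^{-L\ell},\qquad\sup_{z\in Q}\int_{\R^n\setminus\Omega_Q}|K(z,y)|\,dy\lc2^{-(j-L)\kappa}.
\]
Then, with $\eps=\kappa(1/q-1/p)$,
\begin{equation}\label{averagedbound}
\big\|\E_{j-m}|Tf|\big\|_p\lc2^{-\eps m}2^{-j\kappa/p}\|f\|_p,\qquad0\le m\le j .
\end{equation}
\end{lemma}

\begin{proof}
Let $L=j-m$. The sublinear operator $f\mapsto\E_L|Tf|$ has norm $O(2^{-j\kappa/q})$ on $L^q$. Now let $\|f\|_\infty\le1$ and let $Q$ have side length $2^{-L}$. Splitting $f$ into its parts on and off $\Omega_Q$, we get
\[
\frac1{|Q|}\int_Q|Tf|\lc2^{LN/q}\,2^{-j\kappa/q}\,2^{-L\ell/q}+2^{-m\kappa}\lc2^{-m\kappa/q}.
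\]
Interpolation between these $L^q$ and $L^\infty$ bounds gives \eqref{averagedbound}.
\end{proof}

\section{$L^p$ Regularity}\label{regularity}

Write $y=(y',y'')\in\R^k\times\R^\ell$. We consider a smooth family of submanifolds $y''=\phi(z,y')$ depending on a parameter $z\in\R^N$, $N>\ell$. The associated Radon transform is
\[
\cR f(z)=\int f(y',\phi(z,y'))\,\chi(z,y')\,dy',
\]
where $\chi$ is smooth and compactly supported in the domain of $\phi$. For $w\in\R^N$ define
\[
\Psi_{z,w}(y',\eta)=\inn{\eta}{D_z\phi(z,y')w},\qquad\eta\in\R^\ell\setminus\{0\}.
\]
This function is linear in $w$. Hence the vectors $w$ for which $(y',\eta)$ is a critical point of $\Psi_{z,w}$ form a subspace $W(z,y',\eta)$ of $\R^N$.

\begin{thm}\label{variable}
Let $r\ge0$ and $\rho>2\ell$ be integers. Suppose that for all $(z,y')\in\supp\chi$ and $\eta\ne0$,
\begin{gather}
\dim W(z,y',\eta)\le r,\label{hyp1}\\
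\rank\nabla^2_{y',\eta}\Psi_{z,w}(y',\eta)\ge\rho\quad\text{for all }w\in W(z,y',\eta)\setminus\{0\}.\label{hyp2}
\end{gather}
Then $\cR:L^p(\R^n)\to L^p_{(N-\ell)/p}(\R^N)$ is bounded for $2+\frac{4r}{\rho-2\ell}<p<\infty$.
\end{thm}

We may assume that $r\le N$. By a partition of unity we may also assume that $\chi$ is supported in a product of two closed balls contained in the domain of $\phi$. Put $\kappa=N-\ell$.

\medskip

\noindent{\bf The dyadic estimate.} For $\la\ge1$ let
\begin{equation}\label{Tlambda}
T_\la f(z)=\la^\ell\iint e^{i\la\inn\eta{\phi(z,y')-y''}}a(z,y',\eta)f(y)\,d\eta\,dy .
\end{equation}
Here $a$ is supported in $\supp\chi\times\{1/2\le|\eta|\le2\}$ and belongs to a fixed bounded subset of $C^\infty$. We claim that, for $p$ as in the theorem,
\begin{equation}\label{dyadic}
\|T_\la f\|_p\lc\la^{-\kappa/p}\|f\|_p .
\end{equation}

For $z,\tilde z$ near a point $z_0$ and $|w|=1$ let
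\[
\Psi_{z,\tilde z,w}=\int_0^1\Psi_{\tilde z+t(z-\tilde z),w}\,dt .
\]
If $w=(z-\tilde z)/|z-\tilde z|$, then
\begin{equation}\label{difference}
\inn\eta{\phi(z,y')-\phi(\tilde z,y')}=|z-\tilde z|\,\Psi_{z,\tilde z,w}(y',\eta).
\end{equation}
As $z,\tilde z\to z_0$, the function $\Psi_{z,\tilde z,w}$ tends to $\Psi_{z_0,w}$ in $C^\infty$, uniformly in $w$.

Fix $(z_0,y_0')\in\supp\chi$ and $\eta_0\ne0$. By \eqref{hyp1} there is a coordinate subspace $V\subset\R^N$ of dimension $N-r$ which meets $W(z_0,y_0',\eta_0)$ only at the origin. We now use \eqref{hyp2} and the compactness of the unit sphere in $\R^N$. They give $c>0$, a ball $U_1$ about $z_0$ and a ball $U_2$ about $(y_0',\eta_0)$ with the following property. For all $z,\tilde z\in U_1$ and $|w|=1$, the function $\Psi=\Psi_{z,\tilde z,w}$ satisfies one of these alternatives:
\begin{enumerate}
\item[(a)] $|\nabla\Psi|\ge c$ on $U_2$.
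\item[(b)] There are a $\rho$-dimensional subspace $P\subset\R^k\times\R^\ell$ and a symmetric form $H$ on $P$, all of whose eigenvalues have modulus at least $2c$, such that $\|\nabla^2\Psi|_P-H\|\le c$ on $U_2$.
\end{enumerate}
Moreover (a) holds whenever $w\in V$.

Let $I=\int e^{i\Lambda\Psi}b$, where $\Lambda\ge1$ and $b$ is a smooth amplitude supported in $U_2$. In case (a), $I$ decays rapidly in $\Lambda$. In case (b), $I=O(\Lambda^{-\rho/2})$. To see this, consider the integral over a plane parallel to $P$ and write its squared modulus as a double integral with phase $\Psi(x+h)-\Psi(x)$. The gradient of this phase in $x$ has size at least $c|h|$, and its higher derivatives are $O(|h|)$. Integration by parts bounds the square by $\int_{P}(1+\Lambda|h|)^{-\rho-1}dh\lc\Lambda^{-\rho}$.

By a finite partition of unity it suffices to prove \eqref{dyadic} when $a$ is supported in $U_1\times U_2$. Fix $h\in[0,1)^N$, put $z_\nu=(\nu+h)/\la$ for $\nu\in\Z^N$, and let
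\[
F_\nu(y)=\int e^{-i\la\inn\eta{\phi(z_\nu,y')-y''}}\,\overline{a(z_\nu,y',\eta)}\,d\eta,\qquad d\mathfrak m=\la^\ell dy .
\]
Here $F_\nu=0$ if $z_\nu\notin U_1$. We have $T_\la f(z_\nu)=\inn f{F_\nu}$, with the inner product of $L^2(\mathfrak m)$. We check the hypotheses of Proposition \ref{density}, with $\gamma=\rho/2-\ell$ and with constants independent of $\la$ and $h$.

Plancherel's theorem in $y''$ gives
\[
\inn{F_\nu}{F_{\nu'}}=(2\pi)^\ell\iint e^{-i\la\inn\eta{\phi(z_\nu,y')-\phi(z_{\nu'},y')}}\,\overline{a(z_\nu,y',\eta)}\,a(z_{\nu'},y',\eta)\,dy'd\eta .
\]
By \eqref{difference} this is an integral of the kind just discussed, with $\Lambda=|\nu-\nu'|$. It is therefore $O((1+|\nu-\nu'|)^{-\rho/2})$, which is \eqref{correlation}.

If $\nu-\nu'\in V$, the inner product decays rapidly. By Schur's test, $\|\sum c_\nu F_\nu\|_2^2\lc\sum|c_\nu|^2$ when $\nu$ runs through one coset of $V\cap\Z^N$. A ball of radius $R\ge1$ meets $O(R^r)$ cosets, so the Cauchy--Schwarz inequality gives \eqref{localL2}.

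Finally, $F_\nu$ vanishes unless $y'$ lies in a fixed ball $B'$, and for every $M$
\begin{equation}\label{kernelbound}
|F_\nu(y)|\le C_M(1+\la|y''-\phi(z_\nu,y')|)^{-M}.
\end{equation}
Given a ball $B$ of radius $R\ge1$, choose $\nu_0\in B$ with $F_{\nu_0}\ne0$; if there is none, take $\Omega_B$ empty. Since $\phi$ is Lipschitz in $z$, the set
\[
\Omega_B=\{y:y'\in B',\ |y''-\phi(z_{\nu_0},y')|\le CR/\la\}
\]
satisfies \eqref{support} if $C$ is large.

As $2r/\gamma=4r/(\rho-2\ell)$, Proposition \ref{density} gives $\sum_\nu|T_\la f(z_\nu)|^p\lc\la^\ell\|f\|_p^p$. Integrating in $h$ we obtain $\la^N\|T_\la f\|_p^p\lc\la^\ell\|f\|_p^p$. This is \eqref{dyadic}.

\medskip

\noindent{\bf Sobolev estimates.} Let $f$ be a Schwartz function. A Littlewood--Paley decomposition in the variable $y''$ gives
\[
\cR f=\cR_0f+\sum_{j\ge1}T_{2^j}f_j .
\]
The operator $\cR_0$ maps $L^p$ continuously to smooth functions with fixed compact support. The operators $T_{2^j}$ have the form \eqref{Tlambda}. The function $f_j$ is a smooth localization of $f$ to frequencies $|\xi''|\approx2^j$. Interpolation between $L^2$ and $L^\infty$ shows that $\sum_j\|f_j\|_p^p\lc\|f\|_p^p$.

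Put $\alpha=\kappa/p$ and fix a large integer $M$. The operator
\[
\widetilde T_j=(I-4^{-j}\Delta_z)^MT_{2^j}
\]
again has the form \eqref{Tlambda}, with amplitudes bounded in $C^\infty$. Thus \eqref{dyadic} applies to it for some exponent $q<p$. By the kernel bound \eqref{kernelbound}, so does Lemma \ref{averaging}. The resulting estimate
\begin{equation}\label{allm}
\big\|\E_{j-m}|\widetilde T_jf_j|\big\|_p\lc2^{-\eps m}2^{-j\alpha}\|f_j\|_p
\end{equation}
extends to all $m\ge0$, perhaps with a smaller $\eps>0$. Indeed, $\|\E_Lg\|_p\lc2^{LN/p'}\|\E_0g\|_p$ for $L<0$ if $g\ge0$ is supported in a fixed bounded set.

Let $w_j(z)=2^{jN}(1+2^j|z|)^{-N-\alpha}$. A dyadic decomposition shows that the kernel of the multiplier $2^{-j\alpha}(1+|\zeta|^2)^{\alpha/2}(1+4^{-j}|\zeta|^2)^{-M}$ is $O(w_j)$. The values of $w_j$ on a cube of side length $2^{-j}$ are comparable. Hence
\[
|(I-\Delta)^{\alpha/2}T_{2^j}f_j|\lc g_j,\qquad g_j:=2^{j\alpha}\,\E_j\big(w_j*|\widetilde T_jf_j|\big).
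\]
For $L\le j$ and $g\ge0$ we have $\E_L(w_j*g)\lc w_L*g\lc w_L*\E_Lg$. So \eqref{allm} implies $\|\E_{j-m}g_j\|_p\lc2^{-\eps m}\|f_j\|_p$ for $m\ge0$.

Let $G$ be any finite sum of the $g_j$. Since $g_j$ is constant on dyadic cubes of side length at most $2^{-j}$,
\[
G^\#\le2\sup_L\sum_{j>L}\E_Lg_j\le2\sum_{m\ge1}\sup_j\E_{j-m}g_j .
\]
Consequently
\[
\|G\|_p\lc\sum_{m\ge1}\Big(\sum_j\|\E_{j-m}g_j\|_p^p\Big)^{1/p}\lc\Big(\sum_j\|f_j\|_p^p\Big)^{1/p}\lc\|f\|_p .
\]
This proves Theorem \ref{variable}.\qed

\medskip

\noindent{\it Remark.} The order $\kappa/p$ cannot be increased. Suppose that $\chi$ and $\nabla_z\phi_1$ do not vanish at $(z_0,y_0')$. Choose $F\in C_c^\infty(\R^\ell)$ with $F(v)=v_1$ near the origin, and let $\beta\geq 0$ be a bump function with small support near $y_0'$. Put
\[
f_\delta(y)=\beta(y')\,F\big(\delta^{-1}(y''-\phi(z_0,y'))\big).
\]
As $\delta\to0$, the functions $w\mapsto\cR f_\delta(z_0+\delta w)$ converge boundedly to a function with nonzero gradient at $w=0$. The limit is bounded and nonconstant, so it is not a polynomial. It therefore pairs nontrivially with some $g$ satisfying $\widehat g\in C_c^\infty(\R^N\setminus\{0\})$. Testing an $L^p\to L^p_\alpha$ bound on $f_\delta$ and $g((\cdot-z_0)/\delta)$ gives $\delta^N\lc\delta^{\ell/p}\delta^{\alpha+N/p'}$, that is, $\alpha\le\kappa/p$.

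\section{Generic Submanifolds and Local Smoothing}\label{generic}

We return to the operators $\cA_t$. After a partition of unity and a rotation, $S$ is a graph $\{(s,g(s))\}$. Then $x-tS$ is the graph of
\[
\phi(x,t,y')=x''-tg(s),\qquad s=(x'-y')/t .
\]
For fixed $(x,t)$, the variables $(y',\eta)$ are coordinates on $N^*S$, through $y=(s,g(s))$ and $\xi=(-Dg(s)^T\eta,\eta)$. For $w=(v,\tau)\in\R^n\times\R$, differentiation gives
\begin{equation}\label{hvtau}
\begin{aligned}
\Psi_{(x,t),w}&=\inn\eta{v''-Dg(s)v'}-\tau\inn\eta{g(s)-Dg(s)s}\\
&=\inn\xi{v-\tau y}=:h_{v,\tau}(y,\xi).
\end{aligned}
\end{equation}
Note that $h_{v,0}=h_v$. Critical points, and the rank of the Hessian at them, do not depend on the coordinates.

To compute at a point $y_0\in S$, write $S$ near $y_0$ as $\{y_0+(s,g(s))\}$, in linear coordinates for which $g(0)=0$ and $Dg(0)=0$. Let $b=v-\tau y_0=(b',b'')$. Then $h_{v,\tau}$ is given by the first line of \eqref{hvtau} with $b$ in place of $v$, and $\II_\xi=\inn\eta{g''(0)}$. It follows that $(y_0,\xi)$ is a critical point if and only if
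\begin{equation}\label{critical}
b''=0,\qquad b'\in\ker\II_\xi .
\end{equation}
At such a point the Hessian in $(s,\eta)$ is
\[
-\begin{pmatrix}A&B^T\\B&0\end{pmatrix},\qquad
A=\inn\eta{g'''(0)(b',\cdot,\cdot)}-\tau\,\II_\xi,\qquad B=g''(0)(b',\cdot).
\]
Here $B$ is an $\ell\times k$ matrix with $\eta^TB=0$. Row and column operations show that the rank of the Hessian equals
\begin{equation}\label{rankformula}
2\rank B+\rank(A|_{\ker B}),
\end{equation}
where $A|_{\ker B}$ is the restriction of the quadratic form.

\begin{proposition}\label{genericity}
Let $k-\ell\ge d$. For generic $S$ the following statements hold at every $(y,\xi)\in N^*S$.
\begin{enumerate}
\item[(i)] $\dim\ker\II_\xi\le d$.
\item[(ii)] If $(y,\xi)$ is critical for $h_{v,\tau}$ and $v\ne\tau y$, the Hessian has rank at least $n-1-d$.
\item[(iii)] If $v=\tau y$ and $\tau\ne0$, the Hessian of $h_{v,\tau}$ at $(y,\xi)$ has rank at least $k-d$.
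\end{enumerate}
In particular, $S$ is of type $(n-1-d,d)$.
\end{proposition}

\begin{proof}
The statements at $y$ depend only on the pair $(g''(0),g'''(0))$, which ranges over a vector space $\mathcal J$. The shear that normalizes $Dg(0)$ does not change this pair. We show that the pairs for which a statement fails lie in a semialgebraic set of codimension greater than $k$. Passing to the closure preserves the codimension. Thom's transversality theorem \cite{GG}, applied to the strata of the corresponding closed set of $3$-jets of immersions, then shows that the embeddings of $X$ avoiding this set are open and dense.

For fixed $\eta$, the condition $\dim\ker\II_\xi\ge d+1$ has codimension $(d+1)(d+2)/2\ge n$, by \eqref{defd}. Letting $\eta$ vary in $S^{\ell-1}$ leaves codimension at least $n-(\ell-1)=k+1$. This handles (i). Statement (iii) follows from (i), since there $B=0$ and $A=-\tau\II_\xi$.

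For (ii) we may normalize $|b'|=|\eta|=1$. The triple $(b',\tau,\eta)$ then ranges over a manifold of dimension $n-1$. Fix such a triple. The linear map from $\mathcal J$ to pairs $(A,B)$, with $A$ symmetric, is onto: first choose $g''(0)$ to prescribe $B$, and then $g'''(0)$ to prescribe $A$. Consider the conditions
\[
\eta^TB=0,\qquad\rank B=\ell-1-i,\qquad\dim\ker(A|_{\ker B})=e .
\]
Imposed in this order, they have codimensions $k$, $\ i(k-\ell+1+i)$ and $e(e+1)/2$. Letting the triple vary lowers the total codimension by at most $n-1$. Hence, outside a semialgebraic set of codimension greater than $k$, every critical point as in (ii) satisfies
\begin{equation}\label{count}
i(k-\ell+1+i)+\tfrac12e(e+1)\le n-1 .
\end{equation}
This implies $e\le d\le k-\ell$. Therefore $ie+\frac12i(i+1)\le i(k-\ell+1+i)$, and \eqref{count} gives $\frac12(i+e)(i+e+1)\le n-1$. Thus $i+e\le d$. By \eqref{rankformula}, the rank of the Hessian is
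\[
2(\ell-1-i)+(k-\ell+1+i-e)=n-1-i-e\ge n-1-d .\qedhere
\]
\end{proof}

\noindent{\bf Proof of Theorems \ref{sobolev} and \ref{localsmoothing}.}
Let $\{\zeta_\nu\}$ be a smooth partition of unity in $x$ by integer translates of one compactly supported function. For $\alpha\ge0$ one has the standard inequality $\|F\|_{L^p_\alpha}^p\lc\sum_\nu\|\zeta_\nu F\|_{L^p_\alpha}^p$. Since $\mu$ has compact support, it suffices to estimate the operators after multiplication by $\zeta_0(x)$. They are then finite sums of operators of the form $\cR$.

For Theorem \ref{sobolev} take $z=x$ and $N=n$. By \eqref{hvtau} and \eqref{critical} with $\tau=0$, the hypotheses \eqref{hyp1} and \eqref{hyp2} hold when $S$ is of type $(\rho,r)$. Theorem \ref{variable} applies with $N-\ell=k$. The statement for generic $S$ follows from Proposition \ref{genericity}.

For Theorem \ref{localsmoothing} take $z=(x,t)$ and $N=n+1$. The assumption $3k>2n+d$ implies $k-\ell\geq d$. By \eqref{critical} and Proposition \ref{genericity}, the hypotheses of Theorem \ref{variable} hold with $r=d+1$ and $\rho=k-d$. Here $\rho-2\ell=3k-2n-d$ and $N-\ell=k+1$.\qed

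\medskip

\noindent{\bf Proof of Corollary \ref{unions}.}
Let $\mu$ be surface measure. Regard $E$ as a subset of $\R^N$, with $N=n+1$ in the first case and $N=n$ in the second. By Frostman's lemma, $E$ carries a probability measure $\omega$ with $\omega(B(z,\delta))\lc\delta^\beta$ for some $\beta>\ell$. The piece of $\omega$ at frequency $2^j$ has $L^1$ norm $O(1)$ and $L^\infty$ norm $O(2^{j(N-\beta)})$. Hence $\omega\in L^{p'}_{-(N-\ell)/p}$ for $1<p<\infty$. For large $p$, Theorem \ref{localsmoothing} or Theorem \ref{sobolev} now gives
\[
\Big|\int\cA_tf(x)\,d\omega\Big|\lc\|f\|_p,\qquad f\in C_c^\infty .
\]
The left side is the integral of $f$ against a nonzero positive measure carried by $\bigcup_E(x-tS)$. This measure is therefore absolutely continuous.\qed

\medskip

\noindent{\it Remark.} Suppose that $\chi(y_0)\ne0$ and that $\II_\xi$ has nullity $r$ at $y_0$, where $|\xi|=1$. Consider a box centered at $y_0$ with sides $c\la^{-1/3}$ along $\ker\II_\xi$, sides $c\la^{-1/2}$ in the other tangent directions, and sides $c$ in the normal directions. Let $F\geq0$ be a bump function adapted to it. For small $c$ the phase $\la\inn\xi{y-y_0}$ is small on the part of $S$ in the box. Thus
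\[
\Big|\int e^{-i\la\inn\xi y}F(y)\,d\mu(y)\Big|\gtrsim\la^{-k/2+r/6}.
\]
The integral is a constant multiple of $\widehat F*\widehat\mu(\la\xi)$. Since $\|\widehat F\|_1\lc1$ and $\widehat F$ decays rapidly beyond the scale $\la^{1/2}$, the decay rate of $\widehat\mu$ is at most $k/2-r/6$. An $L^p\to L^p_{k/p}$ bound implies the decay rate $k/p$. It therefore requires $p\ge2+2r/(3k-r)$, as stated in \S\ref{intro}.

\section{Maximal Functions}\label{maximalfunctions}

In this section $S$ is of type $(\rho,r)$ with $\rho>2\ell$. We write $K_t=t^{-n}K(\cdot/t)$ for dilates, and $M_{HL}$ for the Hardy--Littlewood maximal operator. The critical exponent is below $2$, so the dyadic ranges of $t$ cannot be combined by the usual $\ell^p$ summation. The next lemma takes its place.

\begin{lemma}\label{lacunary}
Let $\psi\in C_c^\infty(\R^n\setminus\{0\})$ and $j\ge1$, and define $K$ by $\widehat K(\xi)=\widehat\mu(\xi)\psi(2^{-j}\xi)$. Then for $1<q<p_\circ'$,
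\[
\Big\|\Big(\sum_{i\in\Z}|K_{2^i}*f|^2\Big)^{1/2}\Big\|_q\lc2^{-jk/q'}\|f\|_q .
\]
\end{lemma}

\begin{proof}
Let $p=q'>p_\circ$. By Khintchine's inequality and duality it suffices to prove
\begin{equation}\label{signs}
\|H\|_p\lc2^{-jk/p}\|f\|_p,\qquad H=\sum_i\pm H_i,\quad H_i=K_{2^i}*f,
\end{equation}
uniformly over finite sums and choices of signs. We may write $H_i=K_{2^i}*f_i$, where $f_i$ is a smooth localization of $f$ to frequencies $\approx2^{j-i}$. Then $\sum_i\|f_i\|_p^p\lc\|f\|_p^p$.

By Theorem \ref{sobolev}, convolution with $K$ has norm $O(2^{-jk/p_1})$ on $L^{p_1}$ for every $p_1\in(p_\circ,\infty)$. In particular $\|\widehat K\|_\infty\lc2^{-jk/p}$. We can also apply Lemma \ref{averaging}, with $N=n$. For a cube $Q$ of side length $2^{-L}$ and center $x_Q$, take $\Omega_Q$ to be the $C2^{-L}$-neighborhood of $x_Q-\supp\mu$. After scaling we obtain
\begin{equation}\label{Hi}
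\|H_i\|_p\lc2^{-jk/p}\|f_i\|_p,\qquad
\big\|\E_{j-i-m}|H_i|\big\|_p\lc2^{-\eps m}2^{-jk/p}\|f_i\|_p
\end{equation}
for $0\le m\le j$.

Let $Q\ni x$ be a dyadic cube of side length $2^{-L}$, $L\in\Z$. We sort the terms $H_i$ according to $m=j-i-L$.

If $m\le0$, the oscillation of $H_i$ on $Q$ is $O(2^mM_{HL}H_i(x))$, because $H_i$ has frequencies $O(2^{j-i})$.

If $1\le m\le j$, the mean of $|H_i|$ over $Q$ equals $\E_{j-i-m}|H_i|(x)$.

If $m>j$, then $2^i<2^{-L}$, and we treat all these terms together. Split $f$ into its parts on and off a large fixed dilate $Q^*$ of $Q$. The functions $\widehat K(2^i\cdot)$ have boundedly overlapping supports. By Plancherel's theorem, the part on $Q^*$ contributes $O(2^{-jk/p}(M_{HL}|f|^2(x))^{1/2})$ to the mean of the absolute value over $Q$. For the other part we use
\[
|K_{2^i}(y)|\lc2^{(j-i)n}(2^{j-i}|y|)^{-n-k},\qquad|y|\ge C2^{-L}.
\]
Its contribution is then $O(\sum_{m>j}2^{-mk}M_{HL}f(x))$, which is smaller.

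Altogether,
\[
H^\#\lc\sum_{m\le0}2^m\sup_iM_{HL}H_i+\sum_{m=1}^j\sup_i\E_{j-i-m}|H_i|+2^{-jk/p}(M_{HL}|f|^2)^{1/2}.
\]
Bound each supremum by the $\ell^p$ norm in $i$, and use \eqref{Hi} and $p>2$. The Fefferman--Stein inequality then gives \eqref{signs}.
\end{proof}

\noindent{\bf Proof of Theorem \ref{maximal}.}
We first check that the generic case falls under the general one. Let $2k\ge n+\sqrt{2n}+3$. Since $d<\sqrt{2n}-1/2$, we have $2k\ge n+d+4$, and Theorem \ref{sobolev} applies with $p_\circ\le2+4d/3$. By \eqref{defd}, $n\ge2d$. Hence $k-1\ge3d/2+1$, and so $p_\circ<k+1$.

\medskip

\noindent{\it The upper bounds.} Assume that $p_\circ<k+1$, so that $q_k:=(k+1)/k$ lies in $(1,p_\circ')$. Decompose $\mu=\sum_{j\ge0}K^j$, where $K^0$ is a Schwartz function and $K^j$, $j\ge1$, is as in Lemma \ref{lacunary}. Let
\[
\cM_jf=\sup_{t>0}|K^j_t*f| .
\]
Then $\cM_0f\lc M_{HL}f$. For $j\ge1$ we have $t\partial_tK^j_t=2^j\widetilde K^j_t$, where the Fourier transform of $\widetilde K^j$ is $2^{-j}\inn\xi\nabla\widehat{K^j}(\xi)$. This is a linear combination, with bounded coefficients, of $n+1$ multipliers of the form in Lemma \ref{lacunary}, with other choices of $\chi$ and $\psi$. The fundamental theorem of calculus on intervals of length $2^{-j}$ gives
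\[
(\cM_jf)^q\lc2^j\int_1^2\Big(\sup_i|K^j_{2^it}*f|^q+\sup_i|\widetilde K^j_{2^it}*f|^q\Big)\,dt .
\]
Lemma \ref{lacunary}, rescaled by $t$, now yields
\begin{equation}\label{Mj}
\|\cM_jf\|_q^q\lc2^{j(k+1-kq)}\|f\|_q^q,\qquad1<q<p_\circ' .
\end{equation}

We sum these estimates by Bourgain's argument from \cite{B85}. Choose $1<q_-<q_k<q_+<p_\circ'$. Let $f\in C_c^\infty$ satisfy $|f|\le\mathbf 1_E$. As $\cM f\lc1$, we need only consider levels $0<\alpha\lc1$. Choose $J\ge0$ with $2^J\approx\alpha^{-1/k}$. Apply \eqref{Mj} with $q_-$ for $j\le J$ and with $q_+$ for $j>J$. Both sums are geometric, and Chebyshev's inequality gives
\[
|\{\cM f>\alpha\}|\lc\sum_\pm\alpha^{-q_\pm}2^{J(k+1-kq_\pm)}|E|\lc\alpha^{-q_k}|E| .
\]
We may assume $\chi\ge0$, and then the inequality extends to indicator functions of Borel sets by monotone convergence and outer regularity. This is the restricted weak type estimate. Interpolation with $L^\infty$ gives boundedness for all $p>q_k$.

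\medskip

\noindent{\it The lower bound.} We adapt Stein's example. Let $S$ be compact without boundary, and let $y_0\in S$ have maximal distance from the origin. Then $y_0\notin T_{y_0}S$. Choose a linear map $\pi:\R^n\to\R^{k+1}$ which is injective on $T_{y_0}S\oplus\R y_0$, and set
\[
f(x)=|\pi x|^{-k}\big(\log(1/|\pi x|)\big)^{-1}\quad\text{if }0<|\pi x|<1/2\text{ and }|x|\le1,
\]
with $f=0$ elsewhere. Then $f\in L^p$ for all $p\le q_k$. The map $(t,y)\mapsto t\pi y$ is a diffeomorphism near $(1,y_0)\in\R\times S$. Thus for every $x$ near $y_0$ there are $t$ near $1$ and $y_1\in S$ near $y_0$ with $\pi x=t\pi y_1$. For $y\in S$ near $y_1$ we have $|\pi(x-ty)|\approx|y-y_1|$, and so $\cA_tf(x)=\infty$. Hence $\cM f=\infty$ on an open set.\qed

\medskip

\noindent{\it Remark.} Let $S$ be the graph of a homogeneous quadratic map $Q:\R^k\to\R^\ell$, and let $\chi\ge0$ be nonzero. Suppose that the form $\inn\eta Q$ has a kernel $V$ of dimension $r$, where $0<r<k$. The linear map $\pi(s,u)=(s\bmod V,\inn\eta u)$ sends $S$ onto a nondegenerate paraboloid of dimension $k-r$ in $\R^{k-r+1}$. The preceding example, with this $\pi$ and with $k-r$ in place of $k$, shows that $\cM$ is unbounded for $p\le(k-r+1)/(k-r)$. The critical exponent of a submanifold can therefore be strictly smaller than that of its quadratic approximations.

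\end{document}
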